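\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Ht}{\mathrm{ht}}

\title{Non-arithmetic Ball Lattices inside Their Ambient Arithmetic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A non-arithmetic lattice $\Gamma$ in $\PU(1,n)$ is virtually a thin subgroup of an arithmetic group $\Lambda$ of higher rank. We study this inclusion when $\Lambda$ is the unitary group of a Hermitian form whose Galois conjugates have real rank at most one. First, when the trace field is quadratic, we prove that every group between $\Gamma$ and $\Lambda$ is commensurable with one of the two. Hence two incommensurable lattices in $\Lambda$ generate an arithmetic group, and $\Gamma$ is virtually a maximal subgroup of $\Lambda$. This holds for cocompact and non-cocompact lattices, including the lattices of Deligne--Mostow and Deraux in $\PU(1,3)$. Secondly, under a bound on Lyapunov exponents, the stabilizer in $\Gamma$ of every rational hyperplane has full limit set, although only finitely many orbits of hyperplanes have finite covolume. The bound holds for eight of the ten classes of non-arithmetic Deligne--Mostow lattices.
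\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
This paper studies the position of a non-arithmetic lattice of $\PU(1,n)$, $n\ge2$, in the integral unitary group of its Hermitian form. For quadratic trace fields we determine all intermediate groups up to finite index, see Theorem \ref{thm: main}. We also show that the lattice is much larger along rational hyperplanes than the finiteness of its totally geodesic subvarieties suggests, see Theorem \ref{thm: hyperplane}.

Non-arithmetic lattices in $\PU(1,2)$ and $\PU(1,3)$ were found by Mostow \cite{Mos}, Deligne--Mostow \cite{DM}, Deraux--Parker--Paupert \cite{DPP}, Deraux \cite{Der} and Yu \cite{Yu}. Yu--Zheng \cite{YZ} completed the commensurability classification of Deligne--Mostow lattices. They showed that the conformal class of the Hermitian form is a complete invariant for the arithmetic ones. For a non-arithmetic lattice $\Gamma$, the form only determines an arithmetic group $\Lambda$ which contains $\Gamma$ with infinite index, and the same $\Lambda$ may contain several incommensurable lattices. Those lattices are separated by the invariants of Kappes--M\"oller \cite{KM} and McMullen \cite{McM17}. One would like to know what they generate, and more generally which groups lie between $\Gamma$ and $\Lambda$.

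We use the following setting. Let $K$ be a CM field with maximal real subfield $F$. Let $(V,h)$ be a nondegenerate $K$-Hermitian space of dimension $n+1\ge3$, and let $L\subset V$ be an $\calO_K$-lattice. We write $\SU(V)$ for the group of $K$-linear isometries of determinant one, and $\Lambda\subset\SU(V)$ for the stabilizer of $L$. Assume that $h$ has signature $(1,n)$ at real places $\sigma_1,\dots,\sigma_r$ of $F$, and is definite at the other real places.

\begin{defn}\label{def: admissible}
A subgroup $\Gamma\subset\Lambda$ is an \emph{admissible lattice} if $\sigma_1(\Gamma)$ is a non-arithmetic lattice in $\SU(1,n)$ with adjoint trace field $F$.
\end{defn}

Every non-arithmetic lattice in the papers quoted above is admissible up to commensurability, see \S\ref{sec: examples}. Non-arithmeticity forces $r\ge2$, so $\Lambda$ is an irreducible lattice in the higher rank group $\SU(1,n)^r$. The main theorem is as follows.

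\begin{thm}\label{thm: main}
Let $\Gamma$ be an admissible lattice with $[F:\QQ]=2$, and let $\Delta$ be any group with $\Gamma\subset\Delta\subset\SU(V)$. Then either $\Gamma$ has finite index in $\Delta$, or $\Delta$ contains a finite-index subgroup of $\Lambda$.
\end{thm}

There are two consequences.

\begin{cor}\label{cor: commensurability}
Let $[F:\QQ]=2$ and let $\Gamma,\Gamma'\subset\Lambda$ be admissible lattices. Then either $\Gamma\cap\Gamma'$ has finite index in both, or $\Gamma$ and $\Gamma'$ generate a finite-index subgroup of $\Lambda$.
\end{cor}

\begin{cor}\label{cor: maximal}
Let $\Gamma$ be an admissible lattice with $[F:\QQ]=2$. Then there are groups $\Gamma\subset\widehat\Gamma\subset\Lambda_0\subset\Lambda$, with $[\widehat\Gamma:\Gamma]$ and $[\Lambda:\Lambda_0]$ finite, such that $\widehat\Gamma$ is a maximal subgroup of $\Lambda_0$ of infinite index.
\end{cor}

Margulis--Soifer \cite{MS} obtained maximal subgroups of infinite index in lattices from Zorn's lemma, which gives no control on their generators; see the survey \cite{GGS}. The groups $\widehat\Gamma$ are finitely presented. For the cocompact Deligne--Mostow lattice with weights $\frac1{12}(3,3,3,7,8)$, the group $\widehat\Gamma$ is word hyperbolic. Theorem \ref{thm: main} is also a case of the question whether a discrete subgroup of a product with dense projections must be a lattice; see \cite{BFML}. The arithmeticity criteria of Venkataramana \cite{Ven} and Chatterji--Venkataramana \cite{CV} start from unipotent subgroups or from lattices of higher rank. A cocompact $\Gamma$ contains neither, and the work lies in producing them in $\Delta$.

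Our second result has no restriction on the degree of $F$. Let $\BB$ be the ball of positive lines at $\sigma_1$. A vector $v\in V$ with $\sigma_1(h(v,v))<0$ defines a \emph{rational hyperplane} $\BB_v\subset\BB$, consisting of the lines orthogonal to $v$. Let $\Gamma_v$ be the stabilizer of $v$ in $\Gamma$. Let $\lambda(\Gamma)$ be the sum of the top Lyapunov exponents of the Galois conjugates $\sigma_2,\dots,\sigma_r$, normalized as in \cite{KM}. We recall the definition in \S\ref{sec: hyperplanes}.

\begin{thm}\label{thm: hyperplane}
Let $\Gamma$ be an admissible lattice with $\lambda(\Gamma)<\frac{n-1}{n}$.
\begin{enumerate}
\item For every rational hyperplane $\BB_v$, the limit set of $\Gamma_v$ is the whole sphere $\partial\BB_v$. In particular, $\Gamma_v$ is Zariski dense in $\SU(1,n-1)$.
\item Rational hyperplanes form infinitely many $\Gamma$-orbits, and outside finitely many orbits $\Gamma_v$ has infinite covolume. If $n=2$, these groups of infinite covolume are not finitely generated.
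\end{enumerate}
The hypothesis holds for eight of the ten commensurability classes of non-arithmetic Deligne--Mostow lattices, see Table \ref{table: examples}.
\end{thm}

Bader--Fisher--Miller--Stover \cite{BFMS} and Baldi--Ullmo \cite{BU} proved that a non-arithmetic ball quotient has only finitely many maximal totally geodesic subvarieties. By Theorem \ref{thm: hyperplane}, finite covolume of the stabilizer cannot be relaxed there to Zariski density, or even to full limit set. In particular, the assertion of \cite[Corollary 1.3.3]{BU} (arXiv version) that such a Zariski dense stabilizer is a lattice fails, even for cocompact $\Gamma$. We do not use that assertion. Theorem \ref{thm: hyperplane} is reminiscent of the infinitely generated Veech groups of McMullen \cite{McM03}.

Both proofs use the modular embedding of $\Gamma$, which was constructed for Deligne--Mostow lattices by Cohen--Wolfart \cite{CW}. The Schwarz lemma makes a height function monotone along geodesics. This idea is McMullen's \cite{McM03,McM22}, who used it for Fuchsian groups with quadratic trace field. The additional ingredient for Theorem \ref{thm: main} is the estimate \eqref{eq: key}, which is uniform over all conjugates of $\Gamma$ in $\Lambda$. It locates the second fixed point of a loxodromic element of such a conjugate.

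We do not construct new lattices, and our results do not decide whether non-arithmetic lattices exist for $n\ge4$. We also do not know whether Theorem \ref{thm: main} holds for trace fields of higher degree.

\medskip
\noindent{\it Organization:}
In \S\ref{sec: prelim} we fix notation and construct the modular embedding. In \S\ref{sec: boundary} we study stabilizers of rational boundary points. Theorem \ref{thm: main} and its corollaries are proved in \S\ref{sec: overgroups}, and Theorem \ref{thm: hyperplane} in \S\ref{sec: hyperplanes}. The examples are listed in \S\ref{sec: examples}.

\section{Preliminary Results}\label{sec: prelim}
Theorems \ref{thm: main} and \ref{thm: hyperplane} for $\Gamma$ follow from the same statements for a finite-index subgroup. So in their proofs we assume that $\Gamma$ is neat, and in particular torsion-free.

\subsection{Complex Hyperbolic Balls}
For $1\le j\le r$, extend $\sigma_j$ to $K$ and put $V_j=V\otimes_{K,\sigma_j}\CC$ and $G_j=\SU(V_j)$. Let $\BB_j$ be the ball of positive lines in $V_j$, so that $\BB=\BB_1$. We fix a Euclidean norm $\|\cdot\|_j$ on $V_j$, and we omit $\sigma_j$ when the place is clear. By Borel's density theorem, $\Gamma$ is Zariski dense in $G_1$, hence in every $G_j$.

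Represent $z\in\BB_j$ by a vector $\hat z$ with $h(\hat z,\hat z)=1$. The distance is given by $\cosh d(z,w)=|h(\hat z,\hat w)|$. For a nonzero isotropic vector $\xi\in V_j$, put
\[
|\xi|_z=|h(\xi,\hat z)|.
\]
If $\eta$ is isotropic and $h(\xi,\eta)=1$, then $(e^t\xi+e^{-t}\eta)/\sqrt2$ represents the unit speed geodesic from $\eta$ to $\xi$. We use the following elementary facts.
\begin{enumerate}
\item[(B1)] The Busemann function $\log|\xi|_z$ is $1$-Lipschitz in $z$, and it decreases at unit speed along geodesics tending to $\xi$.
\item[(B2)] On the geodesic from $\eta$ to $\xi$, we have $|\xi|_z|\eta|_z=\frac12$.
\item[(B3)] For purely imaginary $b$, the transvection $T_b(x)=x+b\,h(x,\xi)\xi$ satisfies
\[
\sinh d(z,T_bz)=|b|\,|\xi|_z^2.
\]
\end{enumerate}

\begin{lem}\label{lem: limit}
Let $z_k\in\BB_j$ tend to $\zeta\in\partial\BB_j$. Let $\eta_k\in V_j$ be isotropic vectors such that $\|\eta_k\|_j$ is bounded away from zero and $|\eta_k|_{z_k}$ is bounded above. Then the lines $\CC\eta_k$ tend to $\zeta$.
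\end{lem}
\begin{proof}
Since $\|\hat z_k\|_j\to\infty$, the pairing of $\eta_k/\|\eta_k\|_j$ with $\hat z_k/\|\hat z_k\|_j$ tends to zero. So every limit point of the lines $\CC\eta_k$ is an isotropic line orthogonal to $\zeta$. In signature $(1,n)$ the only such line is $\zeta$.
\end{proof}

\subsection{Modular Embeddings}
For Deligne--Mostow lattices the next proposition is known, since the Galois conjugates occur in the first cohomology of curves; see \cite{CW,KM}. We give a proof for all admissible lattices.

\begin{prop}\label{prop: embedding}
For $2\le j\le r$, there is a $\Gamma$-equivariant map $f_j\colon\BB_1\to\BB_j$ which is holomorphic or antiholomorphic. In particular, $f_j$ is $1$-Lipschitz.
\end{prop}
\begin{proof}
Let $X=\Gamma\backslash\BB_1$. By \cite[Theorem 1.3.1]{BU} and its proof, each $V_j$ underlies a polarized complex variation of Hodge structure on $X$, and the adjoint variations at all real places together form a polarized $\ZZ$-variation. Its algebraic monodromy group and its generic adjoint Mumford--Tate group are the $\QQ$-simple group $\Res_{F/\QQ}\PU(V)$. Its period map takes values in $\BB_1\times D_2\times\cdots\times D_r$, where $D_j$ is a flag domain of $G_j$. The first component is the identity.

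Fix $j\ge2$. Since the monodromy on $V_j$ is irreducible, the nonzero Hodge bundles have consecutive indices, and no component of the Higgs field between two consecutive ones vanishes identically. The form $h$ is definite on the Hodge bundles, with alternating signs. As the signature is $(1,n)$, exactly one Hodge bundle is positive, and it is a line. Hence there are two or three Hodge bundles. If there are two, the positive line varies holomorphically or antiholomorphically and defines $f_j$. The Lipschitz bound is the Schwarz--Pick lemma for the ball.

Suppose there are three Hodge bundles $E^2,E^1,E^0$. Then $E^1$ is the line. Locally the Higgs field consists of a row of $1$-forms $\alpha_p$, mapping $E^2$ to $E^1$, and a column of $1$-forms $\beta_q$, mapping $E^1$ to $E^0$. Integrability gives $\beta_q\wedge\alpha_p=0$ for all $p,q$. At a general point some $\alpha_p$ and some $\beta_q$ are nonzero, so all these forms are proportional. Thus $\BB_1\to D_j$ has rank at most one. Its fibers have codimension at most one and positive dimension, while $\dim D_j\ge2$.

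The Ax--Schanuel theorem of Bakker--Tsimerman \cite[Theorem 1.1]{BT} implies the following. If a component of the preimage of an algebraic subvariety of the period domain has smaller codimension than that subvariety, then its image in $X$ lies in a proper weakly special subvariety. Apply this to a component of the fiber of $\BB_1\to D_j$ through a Hodge generic point. We obtain a proper weakly special subvariety of positive dimension through a Hodge generic point. Such a subvariety comes from an orbit of a normal $\QQ$-subgroup of the generic Mumford--Tate group. By $\QQ$-simplicity, this orbit is a point or the whole period domain. Since the period map is injective on $\BB_1$, both cases are impossible.
\end{proof}

\subsection{Generation by Unipotent Subgroups}
We need the following theorem, due to Vaserstein \cite{Vas} for $\SL_2$ and to Venkataramana \cite{Ven} in general.

\begin{thm}[Vaserstein, Venkataramana]\label{thm: unipotent}
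Let $\mathbf G$ be a simply connected, absolutely almost simple group over a number field $F$. Assume that its $F$-rank is one and that $\mathbf G(F\otimes\RR)$ has real rank at least two. Let $\mathbf N^{\pm}$ be the unipotent radicals of two opposite minimal parabolic $F$-subgroups. Then finite-index subgroups of $\mathbf N^+(\calO_F)$ and $\mathbf N^-(\calO_F)$ generate a finite-index subgroup of $\mathbf G(\calO_F)$.
\end{thm}

\section{Stabilizers of Rational Boundary Points}\label{sec: boundary}
In this and the next section, we assume $[F:\QQ]=2$. Then $r=2$. The quadratic form $h(x,x)$ over $F$ has $2n+2\ge6$ variables and is indefinite at both real places. By the Hasse--Minkowski theorem, $L$ contains nonzero isotropic vectors.

\subsection{Heights}
Write $f=f_2$, and let $\calG\subset\BB_1\times\BB_2$ be the graph of $f$. For $\delta\in\Lambda$, put $\Gamma^\delta=\delta\Gamma\delta^{-1}$. Then $\delta\calG$ is the graph of a $1$-Lipschitz map which is equivariant for $\Gamma^\delta$.

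For $x=(z,z')\in\BB_1\times\BB_2$ and a nonzero isotropic vector $\xi\in V$, define
\[
\Ht_x(\xi)=|\xi|_z\,|\xi|_{z'}.
\]
We have $\Ht_{gx}(g\xi)=\Ht_x(\xi)$ for $g\in\Lambda$, and $\Ht_x(\varepsilon\xi)=\Ht_x(\xi)$ for $\varepsilon\in\calO_F^\times$.

Fix a compact set $C\subset\BB_1$ such that the complement of $\Gamma C$ is contained in a disjoint union of open horoballs centered at cusps. If $\Gamma$ is cocompact, this means $\Gamma C=\BB_1$. A geodesic ray which does not tend to a cusp meets $\Gamma C$ at arbitrarily large times.

\begin{lem}\label{lem: height}
Let $\xi$ range over the nonzero isotropic vectors of $L$.
\begin{enumerate}
\item If $z_t$ is a geodesic in $\BB_1$ tending to $\xi$, then $\Ht_{(z_t,f(z_t))}(\xi)$ is non-increasing in $t$.
\item There is $c>0$ such that $\Ht_{(z,f(z))}(\xi)\ge c$ for all $\xi$ and all $z\in\Gamma C$.
\item For each $T$, only finitely many lines $K\xi$ have $\Ht_{(z,f(z))}(\xi)\le T$ for some $z\in C$.
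\end{enumerate}
\end{lem}
\begin{proof}
By (B1) and Proposition \ref{prop: embedding}, the logarithm of the first factor decreases at unit speed, and that of the second factor increases at most at unit speed. This proves (1). For $z\in C$, the height is comparable to $\|\xi\|_1\|\xi\|_2$. After multiplying $\xi$ by a unit of $\calO_F$, the two norms are comparable to each other. Since $L$ is discrete in $V_1\times V_2$, we get (3), and also (2) for $z\in C$. The general case of (2) follows from $\Gamma$-invariance.
\end{proof}

\subsection{A Uniform Estimate}
Let $\xi\in L$ be nonzero and isotropic, and put $W=\xi^\perp/K\xi$. The form induced on $W$ is definite at both real places. So the stabilizer of $K\xi$ in $\Lambda$ acts on $W$ through a finite group.

\begin{defn}
A \emph{dilation at $\xi$} is an element $a\in\Lambda$ for which there are a unit $\varepsilon\in\calO_F^\times$ of infinite order and an isotropic vector $\eta\in V$ with
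\[
h(\xi,\eta)=1,\qquad a\xi=\varepsilon\xi,\qquad a\eta=\varepsilon^{-1}\eta,\qquad a=\mathrm{id}\ \text{ on }\{\xi,\eta\}^\perp.
\]
We call $\varepsilon$ the multiplier and $\eta$ the opposite vector of $a$.
\end{defn}

\begin{prop}\label{prop: fixed}
Let $\delta\in\Lambda$, and suppose that $\xi$ is not a cusp of $\Gamma^\delta$. Then $\Gamma^\delta$ contains a dilation at $\xi$. Its opposite vector $\eta$ satisfies
\begin{equation}\label{eq: key}
|\eta|_{z'}\le\frac1{2c}\,|\xi|_z\qquad\text{for all }(z,z')\in\delta\calG,
\end{equation}
where $c$ is the constant in Lemma \ref{lem: height}.
\end{prop}
\begin{proof}
Replacing $\xi$ by $\delta^{-1}\xi\in L$, we may assume $\delta=1$. Let $z_t$ be a geodesic ray tending to $\xi$. Choose $t_k\to\infty$ and distinct $\gamma_k\in\Gamma$ with $\gamma_kz_{t_k}\in C$. By Lemma \ref{lem: height}(1) and (3), there are only finitely many lines $K\gamma_k\xi$. Hence the stabilizer of $K\xi$ in $\Gamma$ is nontrivial. It has no elliptic or parabolic elements, so it contains a loxodromic element $a$.

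The eigenvalue of $a$ on $\xi$ is a unit of the CM field $K$, so it has a power in $\calO_F^\times$. Replacing $a$ by a power, we may assume that $a\xi=\varepsilon\xi$ with $\varepsilon\in\calO_F^\times$, and that $a$ is trivial on $W$. Then $a$ is semisimple with eigenvalues $\varepsilon,\varepsilon^{-1},1,\dots,1$. Its eigenspaces are defined over $K$, so $a$ is a dilation.

Let $A_j\subset\BB_j$ be the geodesic from $\eta$ to $\xi$. This is the axis of $a$ in $\BB_j$. Since $\varepsilon$ has norm $\pm1$, the two translation lengths of $a$ are equal. For $y\in A_1$, we have $d(f(y),af(y))\le d(y,ay)$. The displacement of $a$ is minimal exactly on its axis, so $f(y)\in A_2$.

The function $y\mapsto\Ht_{(y,f(y))}(\xi)$ on $A_1$ is monotone and $a$-periodic, hence constant. Since $A_1$ meets $\Gamma C$, this constant is at least $c$. By (B2), for $y\in A_1$ we obtain
\[
|\eta|_{f(y)}=\frac1{2|\xi|_{f(y)}}\le\frac{|\xi|_y}{2c}.
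\]
For any $z\in\BB_1$, (B1) and the Lipschitz bound give
\[
|\eta|_{f(z)}\le e^{d(z,y)}|\eta|_{f(y)}\le\frac{e^{d(z,y)}|\xi|_y}{2c}.
\]
As $y$ tends to $\xi$ along $A_1$, the numerator on the right tends to $|\xi|_z$. This proves \eqref{eq: key}.
\end{proof}

\section{Overgroups and Commensurability}\label{sec: overgroups}
Until \S\ref{subsec: consequences}, let $\Delta$ be a group with $\Gamma\subset\Delta\subset\Lambda$ and $[\Delta:\Gamma]=\infty$. We show that $\Delta$ has finite index in $\Lambda$.

\subsection{A Sequence of Graphs}
A discrete group containing a lattice contains it with finite index. So $\Delta$ is not discrete in $G_1$, and there are distinct $\delta_k\in\Delta$ tending to the identity in $G_1$. Since $\Lambda$ is discrete in $G_1\times G_2$, these elements leave every compact subset of $G_2$. Fix $(o,o')\in\calG$. After passing to a subsequence, $\delta_ko'$ tends to a point $\zeta\in\partial\BB_2$. For each fixed $\gamma\in\Gamma$ we obtain points
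\begin{equation}\label{eq: sequence}
(z_k,z_k')=\gamma\delta_k(o,o')\in\gamma\delta_k\calG,\qquad z_k\text{ bounded},\qquad z_k'\to\gamma\zeta.
\end{equation}
Since $\Gamma$ is Zariski dense in $G_2$, the orbit $\Gamma\zeta$ lies in no proper real algebraic subset of $\partial\BB_2$.

\subsection{Unipotent Elements}
Fix a nonzero isotropic vector $\xi\in L$. Let $N\subset\SU(V)$ consist of the elements which fix $\xi$ and act trivially on $W$. This is the group of $F$-points of a unipotent radical. There is an exact sequence
\[
1\to Z\to N\xrightarrow{\ \pi\ }W\to0,\qquad \pi(u)=ux-x \pmod{K\xi},
\]
where $x\in V$ is any vector with $h(x,\xi)=1$. Its kernel is $Z=\{T_b: b\in K,\ \overline b=-b\}$, a $\QQ$-vector space of dimension two. If $\pi(u)=w$ and $\pi(u')=w'$, then
\begin{equation}\label{eq: commutator}
[u,u']=T_b\qquad\text{with}\qquad b=\pm\bigl(h(w,w')-h(w',w)\bigr).
\end{equation}

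Suppose $\xi$ is a cusp of $\Gamma^\delta$. The cusp group acts on $\xi$ by roots of unity and on $W$ through a finite group. Hence $\Gamma^\delta\cap N$ is a lattice in the real Heisenberg group at $\sigma_1$. In particular, it meets $Z$ nontrivially, and its image under $\pi$ spans $W\otimes_{F,\sigma_1}\RR$ over $\RR$.

\begin{lem}\label{lem: dilation}
The group $\Delta$ contains a dilation at $\xi$.
\end{lem}
\begin{proof}
By Proposition \ref{prop: fixed}, we may assume that $\xi$ is a cusp of $\Gamma^\delta$ for every $\delta\in\Delta$. Each of these groups contains some $T_b\ne1$. By (B3) and the Lipschitz bound,
\[
|\sigma_2(b)|\,|\xi|_{z'}^2\le|\sigma_1(b)|\,|\xi|_z^2\qquad\text{for }(z,z')\in\delta\calG.
\]
Suppose that $\Delta\cap Z$ has rank one. Then the ratio $|\sigma_1(b)/\sigma_2(b)|$ does not depend on $\delta$. So $|\xi|_{z_k'}$ is bounded along each sequence \eqref{eq: sequence}. Lemma \ref{lem: limit} gives $\gamma\zeta=\CC\xi$ for all $\gamma\in\Gamma$, which is impossible. Therefore $\Delta\cap Z$ has rank two.

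Choose $\gamma\in\Gamma$ with $\gamma\xi\notin K\xi$. Then $\Pi=K\xi+K\gamma\xi$ is a hyperbolic plane, and $\SU(\Pi)\cong\SL_2(F)$. The groups $\Delta\cap Z$ and $\gamma(\Delta\cap Z)\gamma^{-1}$ are arithmetic subgroups of two opposite unipotent radicals of $\SU(\Pi)$. By Theorem \ref{thm: unipotent}, $\Delta$ contains an arithmetic subgroup of $\SU(\Pi)$. Such a subgroup contains a dilation at $\xi$.
\end{proof}

\begin{prop}\label{prop: span}
The group $\pi(\Delta\cap N)$ spans $W$ over $\QQ$.
\end{prop}
\begin{proof}
Let $M$ be its $\QQ$-span. If $a\in\Delta$ is a dilation at $\xi$ with multiplier $\varepsilon$, then $\pi(aua^{-1})=\varepsilon\pi(u)$. Since $F=\QQ(\varepsilon)$, Lemma \ref{lem: dilation} shows that $M$ is an $F$-subspace of $W$. If $\xi$ is a cusp of $\Gamma^\delta$ for some $\delta\in\Delta$, then $M$ spans $W\otimes_{F,\sigma_1}\RR$, so $M=W$.

Otherwise, for each $\delta\in\Delta$, Proposition \ref{prop: fixed} gives a dilation $a_\delta\in\Gamma^\delta$ at $\xi$. Let $\eta_\delta$ be its opposite vector. Write $a=a_1$ and $\eta=\eta_1$ for those attached to the identity, and identify $W$ with $\{\xi,\eta\}^\perp$. Then
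\[
\eta_\delta\equiv\eta+w_\delta\pmod{K\xi}\qquad\text{with }w_\delta\in W.
\]
Since $\calO_F^\times$ has rank one, after replacing $a_\delta$ and $a$ by nonzero powers we may assume that they have the same multiplier $\varepsilon$. Then $a_\delta a^{-1}\in\Delta\cap N$, and modulo $K\xi$ we have
\[
a_\delta a^{-1}\eta\equiv\varepsilon a_\delta(\eta_\delta-w_\delta)\equiv\eta+(1-\varepsilon)w_\delta.
\]
Hence $w_\delta\in M$ for every $\delta\in\Delta$.

Suppose $M\ne W$. Then there is $w\in W\setminus\{0\}$ with $\Tr_{K/F}h(m,w)=0$ for all $m\in M$. At the place $\sigma_2$, all the lines $\CC\eta_\delta$ therefore lie in
\[
\Sigma=\bigl\{\CC x\in\partial\BB_2:\ \mathrm{Re}\bigl(h(x,w)\,h(\xi,x)\bigr)=0\bigr\}.
\]
This is a proper real algebraic subset, since it misses the isotropic vectors congruent to $\eta+w$ modulo $\CC\xi$.

Fix $\gamma\in\Gamma$ and consider the sequence \eqref{eq: sequence}. By \eqref{eq: key},
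\[
|\eta_{\gamma\delta_k}|_{z_k'}\le\frac1{2c}|\xi|_{z_k},
\]
and the right-hand side is bounded. The norms $\|\eta_{\gamma\delta_k}\|_2$ are bounded away from zero, because $h(\xi,\eta_{\gamma\delta_k})=1$. By Lemma \ref{lem: limit}, the lines $\CC\eta_{\gamma\delta_k}$ tend to $\gamma\zeta$. So $\Gamma\zeta\subset\Sigma$, a contradiction.
\end{proof}

\begin{prop}\label{prop: integral}
The group $\Delta$ has finite index in $\Lambda$.
\end{prop}
\begin{proof}
By Proposition \ref{prop: span} and \eqref{eq: commutator}, the groups $\pi(\Delta\cap N)$ and $\Delta\cap Z$ have full rank in $W$ and $Z$. Hence $\Delta\cap N$ has finite index in $\Lambda\cap N$. If $\gamma\in\Gamma$ moves the line $K\xi$, then $\gamma N\gamma^{-1}$ is opposite to $N$, and the same statement holds for it. Now apply Theorem \ref{thm: unipotent} to $\SU(V)$.
\end{proof}

\subsection{Proof of the Main Theorem and Its Corollaries}\label{subsec: consequences}
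By Margulis's commensurator theorem \cite{Mar}, the non-arithmetic lattice $\Gamma$ has finite index in its commensurator in $G_1$.

\begin{proof}[Proof of Corollary \ref{cor: commensurability}]
Suppose $\langle\Gamma,\Gamma'\rangle$ has infinite index in $\Lambda$. By Proposition \ref{prop: integral}, it contains $\Gamma$ with finite index. So it is a lattice in $G_1$, and it also contains $\Gamma'$ with finite index.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Suppose $[\Delta:\Gamma]=\infty$. Then some $g\in\Delta$ does not commensurate $\Gamma$. Since $g$ commensurates $\Lambda$, the group $\Gamma'=g\Gamma g^{-1}\cap\Lambda$ has finite index in $g\Gamma g^{-1}$ and is an admissible lattice. By Corollary \ref{cor: commensurability}, the subgroup $\langle\Gamma,\Gamma'\rangle$ of $\Delta$ has finite index in $\Lambda$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: maximal}]
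Let $\widehat\Gamma$ be the commensurator of $\Gamma$ in $\Lambda$. It contains every subgroup of $\Lambda$ in which $\Gamma$ has finite index. By Proposition \ref{prop: integral}, every subgroup of $\Lambda$ which strictly contains $\widehat\Gamma$ has finite index in $\Lambda$.

The group $\Gamma$ is Zariski dense in $\Res_{F/\QQ}\SU(V)$. By strong approximation \cite{Wei}, its closure in the congruence completion of $\Lambda$ is open. The congruence kernel of $\Lambda$ is finite, because $\SU(V)$ is isotropic over $F$ and has total real rank two \cite{Rag}. So the closure of $\Gamma$ in the profinite completion of $\Lambda$ is open, and only finitely many finite-index subgroups of $\Lambda$ contain $\widehat\Gamma$. Let $\Lambda_0$ be their intersection. It is not discrete in $G_1$, so $[\Lambda_0:\widehat\Gamma]=\infty$. By construction, no group lies strictly between $\widehat\Gamma$ and $\Lambda_0$.
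\end{proof}

\section{Stabilizers of Rational Hyperplanes}\label{sec: hyperplanes}
In this section $F$ has arbitrary degree. We compare the volume growth of a rational hyperplane $\BB_v$ with the number of integral vectors in $\Lambda v$.

\subsection{Lyapunov Exponents}
Fix $o\in\BB_1$ and a one-parameter group $a_t\subset G_1$ with eigenvalues $e^t,e^{-t},1,\dots,1$ whose axis contains $o$. For $g\in G_1$ and $T>0$, put
\[
D_T(g)=\sum_{j=2}^r d\bigl(f_j(go),f_j(ga_To)\bigr).
\]
This is a continuous function on $\Gamma\backslash G_1$, bounded by $(r-1)T$. It satisfies $D_{T+T'}(g)\le D_T(g)+D_{T'}(ga_T)$. Using the invariant probability measure, we define
\[
\lambda(\Gamma)=\lim_{T\to\infty}\frac1T\int_{\Gamma\backslash G_1}D_T(g)\,dg.
\]
Parallel transport in $V_j$ from $z$ to $w$ has operator norm $e^{d(f_j(z),f_j(w))}$ for the Hodge norms. So $\lambda(\Gamma)$ is the sum of the top Lyapunov exponents of $V_2,\dots,V_r$, where the top exponent of $V_1$ is $1$. This is the normalization of \cite{KM}.

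\subsection{Counting Integral Vectors}
Fix a rational hyperplane $\BB_v$. Let $S_j\subset G_j$ be the stabilizer of $v$, so that $S_1\cong\SU(1,n-1)$.

\begin{lem}\label{lem: count}
Fix $A>0$. For $R\ge1$, the number of $w\in\Lambda v$ with
\[
\|w\|_1\le A,\qquad\prod_{j=2}^r\|w\|_j\le Ae^R
\]
is $O(R^{r-1}e^{2nR})$.
\end{lem}
\begin{proof}
Put $G=\prod G_j$ and $S=\prod S_j$. The orbit $G_jv$ is a level set of a real quadratic form in $2n+2$ variables. On it, $\|w\|_j$ is bounded away from zero, and the invariant measure of $\{\|w\|_j\le T\}$ is $O(T^{2n})$. By a dyadic decomposition, the subset $E_R\subset G/S$ defined by the two inequalities has measure $O(R^{r-1}e^{2nR})$. The same bound holds for $BE_R$, where $B$ is a fixed compact neighborhood of the identity in $G$.

The group $\Lambda\cap S$ is an arithmetic subgroup of the semisimple group $\SU(v^\perp)$, hence a lattice in $S$. By unfolding, the integral over $G/\Lambda$ of the function
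\[
g\Lambda\mapsto\#\{w\in\Lambda v: gw\in BE_R\}
\]
is a constant multiple of the measure of $BE_R$. On the image of $B$, this function is at least $\#(\Lambda v\cap E_R)$.
\end{proof}

\subsection{Limit Sets}
\begin{proof}[Proof of Theorem \ref{thm: hyperplane}]
An element of $\Lambda$ preserving $\BB_v$ multiplies $v$ by a root of unity in $K$. So $\Gamma_v$ has finite index in the stabilizer of $\BB_v$ in $\Gamma$.

(1) A proper closed connected subgroup of $G_1$ containing $S_1$ preserves $\BB_v$. By Ratner's theorem on orbit closures \cite{Rat}, either $\Gamma_v$ has finite covolume in $\BB_v$, or $\Gamma S_1$ is dense in $G_1$. In the first case the limit set is $\partial\BB_v$. We treat the second case.

Choose $o\in\BB_v$ and $a_t\subset S_1$. Let $\xi^\pm$ be the limits of $a_to$ as $t\to\pm\infty$, and let $U\subset S_1$ be the horospherical subgroup fixing $\xi^-$. Then $U$ acts simply transitively on $\partial\BB_v\setminus\{\xi^-\}$. The map $u\mapsto a_{-t}ua_t$ multiplies the Haar measure of $U$ by $e^{2(n-1)t}$.

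Suppose that the complement $\Omega\subset\partial\BB_v$ of the limit set of $\Gamma_v$ is nonempty. Choose a compact set $O\subset U$ with nonempty interior and $O\xi^+\subset\Omega$. Let $\nu$ be the normalized Haar measure on $O$. Since $\Gamma S_1$ is dense, Shah's theorem on expanding translates \cite[Theorem 1.4]{Sha} says that the image of $\nu$ under $u\mapsto\Gamma ua_t$ converges, as $t\to\infty$, to the invariant probability measure on $\Gamma\backslash G_1$.

Choose numbers with $\lambda(\Gamma)<\lambda_1<\lambda_2<\frac{n-1}n$, and choose $T$ with $\int D_T<\lambda_1T$. Let $R=mT$ with $m$ a large integer. By subadditivity and equidistribution,
\[
\int_O D_R(u)\,d\nu(u)\le\sum_{i=0}^{m-1}\int_O D_T(ua_{iT})\,d\nu(u)\le\lambda_1R.
\]
Put $3\kappa=1-\lambda_1/\lambda_2$. By Markov's inequality, $D_R(u)\le\lambda_2R$ on a set of $\nu$-measure at least $3\kappa$. Choose $\rho$ such that the set of $\Gamma g$ with $d(go,\Gamma o)<\rho$ has measure greater than $1-\kappa$. For large $m$, we obtain a set $O_R\subset O$ with $\nu(O_R)\ge\kappa$, such that each $u\in O_R$ satisfies
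\[
D_R(u)\le\lambda_2R\qquad\text{and}\qquad d(ua_Ro,\gamma_uo)<\rho\quad\text{for some }\gamma_u\in\Gamma.
\]
Choose $\gamma_u$ measurably and put $w_u=\gamma_u^{-1}v$. We bound the number of values of $u\mapsto w_u$ and the measure of its fibers. All implied constants are independent of $R$.

The hyperplane $\gamma_u^{-1}\BB_v$ passes within distance $\rho$ of $o$, and $h(w_u,w_u)=h(v,v)$. So $\|w_u\|_1$ is bounded. Put $o_j=f_j(o)$. Since $f_j$ is equivariant and $1$-Lipschitz,
\[
\sum_{j=2}^r\log\|w_u\|_j\le\sum_{j=2}^r d(o_j,\gamma_uo_j)+O(1)\le D_R(u)+O(1)\le\lambda_2R+O(1).
\]
By Lemma \ref{lem: count}, the vector $w_u$ takes $O(R^{r-1}e^{2n\lambda_2R})$ values.

Let $E$ be the closure in $\BB_v\cup\partial\BB_v$ of the $2\rho$-neighborhood of $\{ua_to:u\in O,\ t\ge0\}$. It is a compact subset of $\BB_v\cup\Omega$, on which $\Gamma_v$ acts properly discontinuously. So the set $\Phi=\{\gamma\in\Gamma_v:\gamma E\cap E\ne\emptyset\}$ is finite. If $w_u=w_{u'}$, then $\gamma=\gamma_{u'}\gamma_u^{-1}$ fixes $v$ and
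\[
d(\gamma ua_Ro,\,u'a_Ro)<2\rho.
\]
Hence $\gamma\in\Phi$. For fixed $u$, the point $u'a_Ro$ therefore lies in one of $|\Phi|$ balls of radius $2\rho$. If $u'a_Ro$ and $u''a_Ro$ lie in the same such ball, then $a_{-R}(u')^{-1}u''a_R$ lies in a fixed compact subset of $U$. So every fiber of $u\mapsto w_u$ has $\nu$-measure $O(e^{-2(n-1)R})$.

Combining the two bounds, we get
\[
\kappa\le\nu(O_R)=O\bigl(R^{r-1}e^{2(n\lambda_2-n+1)R}\bigr).
\]
The right-hand side tends to zero, a contradiction. So the limit set is $\partial\BB_v$. Zariski density follows, since the limit set of a discrete subgroup which is not Zariski dense lies in the boundary of a proper totally geodesic subspace.

(2) The class of $h(v,v)$ in $F^\times/N_{K/F}(K^\times)$ depends only on the $\Gamma$-orbit of $\BB_v$. By weak approximation it takes infinitely many values, so there are infinitely many orbits. A hyperplane of finite covolume gives a maximal properly immersed totally geodesic submanifold of $\Gamma\backslash\BB$. By \cite[Theorem 1.1]{BFMS}, there are only finitely many of these. Finally, a finitely generated Fuchsian group whose limit set is the circle has finite covolume.

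The statement on Deligne--Mostow lattices is checked in the next section.
\end{proof}

\section{List of Examples}\label{sec: examples}

\subsection{Deligne--Mostow Lattices}
A Deligne--Mostow group with common denominator $d$ preserves a Hermitian lattice over $\ZZ[\zeta_d]$, and its adjoint trace field is $\QQ(\zeta_d)\cap\RR$ \cite[\S12]{DM}. Its determinants are roots of unity, so a finite-index subgroup lies in the special unitary group. For $n=2$, every indefinite Galois conjugate has signature $(1,2)$ up to sign. For $\frac1{12}(3,3,3,3,5,7)$, the conjugate weights $\frac1{12}(3,3,3,3,1,11)$ have sum $2$, so the conjugate signature is $(1,3)$ up to sign. The signs can be adjusted by scaling $h$ by an element of $F^\times$. Hence all non-arithmetic Deligne--Mostow lattices are admissible up to commensurability.

Table \ref{table: examples} lists the ten classes, numbered as in \cite[Table 2]{YZ}. The Lyapunov exponents are those computed by Kappes--M\"oller \cite{KM}. The threshold in Theorem \ref{thm: hyperplane} is $\frac23$ in the first row and $\frac12$ in the others. The last two columns record whether the hypotheses of our theorems hold.

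\begin{table}[ht]
\centering
\small
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|l|l|l|l|l|c|c|}
\hline
No. & $(n,d)$ & Numerators & Cocompact & $\lambda(\Gamma)$ & Thm.~\ref{thm: main} & Thm.~\ref{thm: hyperplane}\\
\hline
58 & $(3,12)$ & $(3,3,3,3,5,7)$ & no & $25/93$ & yes & yes\\
71--72 & $(2,12)$ & $(3,3,3,7,8)$ & yes & $5/13$ & yes & yes\\
73 & $(2,12)$ & $(3,3,5,6,7)$ & no & $5/17$ & yes & yes\\
74 & $(2,12)$ & $(4,4,4,5,7)$ & no & $7/22$ & yes & yes\\
87--89 & $(2,18)$ & $(7,7,7,7,8)$ & yes & $5/16$ & -- & yes\\
90--91 & $(2,20)$ & $(5,5,5,11,14)$ & yes & $(3+4)/11$ & -- & --\\
92 & $(2,20)$ & $(6,6,6,9,13)$ & yes & $11/46$ & -- & yes\\
93--95 & $(2,24)$ & $(4,4,4,17,19)$ & yes & $7/22$ & -- & yes\\
99--101 & $(2,30)$ & $(5,5,5,22,23)$ & yes & $(7+16)/37$ & -- & --\\
102--104 & $(2,42)$ & $(7,7,7,29,34)$ & yes & $(13+16)/61$ & -- & yes\\
\hline
\end{tabular}
\medskip
\caption{Non-arithmetic Deligne--Mostow lattices}
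\label{table: examples}
\end{table}

The three classes with $(n,d)=(2,12)$ have Hermitian forms of odd rank with the same signatures up to sign. These forms are conformal by \cite[Proposition 6.2]{YZ}. So, after passing to finite-index subgroups, the three lattices lie in a single group $\Lambda$. By Corollary \ref{cor: commensurability}, any two of them generate a finite-index subgroup of $\Lambda$, for every choice of the conformal identifications.

\subsection{Other Lattices}
The non-arithmetic lattices of \cite{DPP,Der,Yu} contain complex reflections. The eigenvalues of a reflection have different multiplicities, so it gives an idempotent of rank one in the central simple algebra defining the $F$-form of the group. This algebra is therefore split, and the $F$-form is $\PU(V)$ for a Hermitian space $V$ over a CM field. By integrality \cite[Theorem 1.3.1]{BU}, a finite-index subgroup lifts to $\SU(V)$ and preserves a lattice $L$.

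The condition on signatures is automatic for $n=2$. For Deraux's lattice in $\PU(1,3)$, the Gram matrix in \cite[\S3]{Yu} has leading principal minors $1,\frac23,\frac13,-\frac{2+\sqrt3}9$. Their signs do not change under $\sqrt3\mapsto-\sqrt3$, so the condition holds here too. Thus Theorem \ref{thm: main} applies to every non-arithmetic lattice in these papers with quadratic trace field, including the lattices of Deraux and Yu with trace field $\QQ(\sqrt3)$.

\end{document}
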